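# Generic blow-up for the nonlinear heat equation in every dimension and for every exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $u_t=\Delta u+|u|^{p-1}u$ on $\mathbb R^N$ or on a smooth bounded domain, for any $N\ge1$ and $p>1$, with no sign or symmetry assumption. We prove that for an open dense subset of the data that blow up, blow-up occurs at a single point, at the ODE rate, and with the nondegenerate logarithmic profile. The proof reads the singularity off the regularity of the life-span. In particular, blow-up has the ODE rate exactly where the life-span is locally Lipschitz, and this holds almost everywhere along ordered lines of data. We also prove two conjectures of Tayachi and Weissler on life-span asymptotics.

## 1. Introduction

Let $N\ge1$ and $p>1$, and let $\Omega$ be $\mathbb R^N$ or a smooth bounded domain. We study
$$u_t=\Delta u+f(u),\qquad f(u)=|u|^{p-1}u,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0\in X:=C_0(\Omega).$$
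Let $\|\cdot\|$ be the supremum norm, $T=T(u_0)$ the life-span, and $\mathcal B=\{u_0\in X:T(u_0)<\infty\}$. Put
$$\beta=\frac1{p-1},\qquad q=p\beta=\beta+1,\qquad \kappa=\beta^\beta,\qquad M(t)=\|u(t)\|,\qquad \tau=T-t .$$
Blow-up is of *type I* if $\tau^\beta M$ is bounded, and of *type II* otherwise. It is of *ODE type* if $\tau^\beta M\to\kappa$.

A point $a\in\overline\Omega$ is a *blow-up point* if $u$ is unbounded near $(a,T)$. Extending $u$ by zero, set
$$w_a(y,s)=\tau^\beta u(a+y\sqrt\tau,t),\qquad s=-\log\tau,\qquad \rho(y)=(4\pi)^{-N/2}e^{-|y|^2/4}.$$
A blow-up point is *nondegenerate* if, for one choice of sign,
$$\pm w_a(y,s)=\kappa-\frac{\kappa}{4ps}\big(|y|^2-2N\big)+o(1/s)\quad\text{in }L^2_\rho .$$
Let $\mathcal G\subset\mathcal B$ be the set of data whose blow-up is of ODE type and occurs at exactly one point, this point being interior and nondegenerate.

### Known results

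If $(N-2)p<N+2$, blow-up on $\mathbb R^N$ is of type I [GK, GMS]. The possible local behaviours were classified in [FK, V2]. Nondegenerate solutions were constructed in [BK, MZ1]. Their stability was proved in [FMZ] for subcritical $p$, and in [H] for all $p$ and solutions bounded below. For critical $p$, type I blow-up is stable [CMR].

For supercritical $p$ there are also nonconstant self-similar singularities (see [CRS]) and many type II singularities [HV2, C, dPMWZ]. No nonradial classification is known. Wang, Wei and Wu [WWW] proved that ODE behaviour is stable under changes of the base point.

Genericity was known in two settings.

* Herrero and Velázquez [HV1] proved that single-point nondegenerate blow-up is generic for nonnegative solutions when $N=1$. A higher-dimensional manuscript of theirs is reported in [MZ3]. It was never published, and I have not seen it.
* Matano and Merle [MM] treated radial solutions for supercritical $p$. On a ray of nonnegative radial data, they obtain type I blow-up apart from finitely many exceptions. Their method uses intersection numbers.

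For subcritical $p$, Groisman, Rossi and Zaag [GRZ] proved a Lipschitz estimate for $T$ with a logarithmic loss. Tayachi and Weissler [TW] found the order of $T(\lambda\varphi)$ for singular and slowly decaying $\varphi$. In [TW, Section 6] they conjectured the exact limits, which were known when $(N-2)p<N+2$.

### New results

**Theorem 1.** *For all $N\ge1$ and $p>1$, the set $\mathcal G$ is open in $X$ and dense in $\mathcal B$. Its nonnegative elements are dense among the nonnegative elements of $\mathcal B$. If $u_0\in\mathcal G$ has blow-up point $a$, then, up to sign,*
$$\tau^\beta u\big(a+z\sqrt{\tau|\log\tau|},t\big)\to\Phi(z):=\Big(p-1+\tfrac{(p-1)^2}{4p}|z|^2\Big)^{-\beta}\quad\text{as }t\to T,\tag{1}$$
*locally uniformly in $z$, and*
$$u(x,T)=(1+o(1))\Big(\frac{8p\,|\log|x-a||}{(p-1)^2|x-a|^2}\Big)^{\beta}\quad\text{as }x\to a.\tag{2}$$

Call $h\in X$ *admissible* for $u_0$ if $h\ge c|u_0|^p$ for some $c>0$. For example, $|u_0|$ is admissible.

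**Theorem 2.** *There is $\varepsilon_0=\varepsilon_0(N,p,\Omega)>0$ such that the following are equivalent for $u_0\in\mathcal B$.*

* (i) *The blow-up is of ODE type.*
* (ii) *$\|\nabla u(t_0)\|^2<\varepsilon_0M(t_0)^{p+1}$ for some $t_0\in(0,T)$.*
* (iii) *$T$ is finite and Lipschitz in a neighbourhood of $u_0$.*
* (iv) *For some admissible $h$ and some $L>0$, $T(u_0+\lambda h)\ge T(u_0)-L|\lambda|$ for all small $|\lambda|$.*

*Moreover, let $h$ be admissible for some $u_*\in X$. Then for almost every $\lambda\in\mathbb R$, the solution with data $u_*+\lambda h$ is either global or has ODE type blow-up.*

Thus type II and nonconstant self-similar blow-up occur only for a null set of $\lambda$ on every ray $\lambda\varphi$ with $\varphi\ge0$.

**Theorem 3.** *Let $\Omega=\mathbb R^N$, $0<\gamma<\min(N,2\beta)$ and $\vartheta=(\beta-\gamma/2)^{-1}$. Let $\psi=\omega|x|^{-\gamma}$, where $\omega\ge0$ is bounded, nonzero and homogeneous of degree $0$. Suppose that $|\varphi|\le C|x|^{-\gamma}$ and that $\mu^\gamma\varphi(\mu\,\cdot)\to\psi$ in $L^1_{\rm loc}$ as $\mu\to0$ (respectively $\mu\to\infty$). Then*
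$$\lambda^\vartheta T(\lambda\varphi)\to T(\psi)\quad\text{as }\lambda\to\infty\ \text{(respectively }\lambda\to0),$$
*and the blow-up is of ODE type for all large (respectively small) $\lambda>0$.*

The cases $\varphi=\psi\mathbf 1_{|x|\le\epsilon}$ and $\varphi=\psi\mathbf 1_{|x|\ge R}$ are the two conjectures of [TW].

The main new assertions are Theorem 2 and the density in Theorem 1. Openness and the passage from nondegeneracy to (1)–(2) are known in most cases [FMZ, H, V1]. I include short proofs covering the present setting.

### Method and conventions

Along an ordered line, $T$ is piecewise monotone and hence differentiable almost everywhere. A first-order lower bound on $T$ forces ODE blow-up (Sections 2–3). A continuous function can also be touched from below by a paraboloid at a dense set of points. Such a second-order bound forces a single nondegenerate blow-up point (Sections 4–6).

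Several ingredients have precedents. The comparison of a linearized solution with $|u|^p$ adapts a device of Friedman and McLeod [FM]. Estimates like those of Proposition 4 were derived from a Liouville theorem in [MZ2] for subcritical $p$. The mode analysis follows [FK, V1, V2]. Ordered perturbations are central to the genericity theorems of [FRS, CCMS]. Linear modes and the density of the range of the linearized flow are used for mean curvature flow in [SX, Sz].

We use comparison, $C^1$ dependence on the data, lower semicontinuity of $T$, and parabolic regularity without comment. The function $M$ is locally Lipschitz for $t>0$ and satisfies $M'\le M^p$, so $M\ge\kappa\tau^{-\beta}$. We write $\langle y\rangle=(1+|y|^2)^{1/2}$, $\mathbb E z=\int z\rho$, and $\|\cdot\|_\rho$ for the $L^2_\rho$ norm. The operator $\mathcal A=\Delta-\frac y2\cdot\nabla$ has eigenvalue $-j/2$ on Hermite polynomials of degree $j$.

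## 2. Flat solutions stay flat

**Proposition 4.** *There are $\varepsilon_0,C>0$, depending only on $N,p,\Omega$, with the following property. Let $u$ be a maximal solution with bounded data at time $t_0$. No decay is required if $\Omega=\mathbb R^N$. Suppose that*
$$M_0:=M(t_0)>0,\qquad \|\nabla u(t_0)\|^2\le\varepsilon_0M_0^{p+1}.$$
*Put $t_1=t_0+\beta(1-2^{1-p})M_0^{1-p}$, so that $M\le2M_0$ on $[t_0,t_1]$. Then $M(t_1)\ge M_0$ and $T<\infty$. Moreover, there is a decreasing function $k:[t_1,T)\to(0,\frac1{2N}]$ such that, on $[t_1,T)$,*
$$1-Nk\le M'/M^p\le1,\qquad |\nabla u|^2\le CkM^p(M-|u|),\tag{3}$$
$$k\le \frac C{\log(2+M/M_0)},\qquad \int_{t_1}^Tk^2M^{p-1}\,dt\le C.\tag{4}$$

*Proof.* Where $u\ne0$, the function $\theta=\beta|u|^{1-p}$ satisfies
$$\theta_t=\Delta\theta-q|\nabla\theta|^2/\theta-1 .\tag{5}$$
Let $k_0>0$ be small and define
$$m=\beta M^{1-p}=\inf_x\theta,\qquad r=\frac\theta m,\qquad g=\frac{|\nabla\theta|^2}m,$$
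$$\frac1{k(t)}=\frac1{k_0}+\int_{t_1}^t\frac{dt'}{m},\qquad \phi=k\,e^{(r-1)/N}.$$
Note that $|\nabla u|^2=\beta M^{p+1}r^{-2q}g$.

If $\Omega=\mathbb R^N$, let $\varpi=1$. Otherwise fix a smooth function $1\le\varpi\le2$ with $\partial_\nu\varpi<2H\varpi$ on $\partial\Omega$, where $H$ is the sum of the principal curvatures. We shall show that
$$\text{(I)}\quad D^2\theta\le\phi\,\mathrm{Id}\ \text{ on }\{u\ne0\},\qquad\qquad\text{(II)}\quad \varpi|\nabla u|^2\le13\beta kM^{p+1}$$
on $[t_1,T)$. We choose $k_0$ first and $\varepsilon_0$ afterwards.

*Step 1: the time $t_1$.* If $\Omega$ is bounded, then $M_0\le\|\nabla u(t_0)\|\operatorname{diam}\Omega$, so $M_0\to\infty$ as $\varepsilon_0\to0$. Rescale about arbitrary points so that $M_0=1$, and let $\varepsilon_0\to0$. Along subsequences, the data converge locally to a constant on $\mathbb R^N$, or to zero on a half-space. The solutions converge to the corresponding ODE solution. Hence
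$$M(t_1)/M_0\to2,\qquad M_0^{-p-1}\|\nabla u(t_1)\|^2+M_0^{-p}\|D^2u(t_1)\|\to0 .$$
We also have
$$|D^2\theta|\le Cr^{2q}\big(M^{-p}|D^2u|+M^{-p-1}|\nabla u|^2\big).\tag{6}$$
So for small $\varepsilon_0$, (I) and (II) hold at $t_1$ with their right sides halved.

The supremum of the ratios of the left sides to the right sides is continuous in $t$, because $\phi$ absorbs the negative powers of $|u|$. Suppose that it first equals $1$ at $t^*\in(t_1,T)$.

*Step 2: consequences on $[t_1,t^*]$.* Applying (5) and (I) near almost minimum points of $\theta$ gives
$$-1\le m'\le-1+Nk .\tag{7}$$
So $M$ increases, and $|u|\le2M(t^*)$ on $[t_0,t^*]$. Parabolic regularity and (6) give $|D^2\theta|\le Cr^{2q}$ at $t^*$, with $C$ independent of $k_0$.

Starting at $x$, move in the direction $-\nabla\theta(x)$ for the distance $|\nabla\theta(x)|/\phi(x)$. By (I), $\theta$ does not increase along this segment. The segment therefore stays in $\{u\neq0\}$, and $\theta$ drops by at least $|\nabla\theta(x)|^2/(2\phi(x))$. Since $\theta\ge m$, we get $g\le2\phi(r-1)$. Together with (II), this gives
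$$g\le6k(r-1)\quad\text{if }r\le2,\qquad g\le13kr^{2q}\quad\text{for all }r.\tag{8}$$

We may assume that equality in (I) or (II) is attained at a point $(x,t^*)$. Indeed, on $\mathbb R^N$ we can pass to a limit of translates of $u$, keeping the functions $M,m,k$. Time derivatives at $t^*$ are understood as limits of backward difference quotients along a sequence.

*Step 3: equality in (II) is impossible.* By (8), such a point has $|u|^{p-1}\le M^{p-1}/2$. It is a positive spatial maximum of $P=\varpi|\nabla u|^2$. On $\partial\Omega$ we have $\Delta u=0$, so $\partial_\nu|\nabla u|^2=-2H|\nabla u|^2$, and $\partial_\nu P<0$ where $P>0$. The point is therefore interior.

Since $(\partial_t-\Delta)|\nabla u|^2\le2p|u|^{p-1}|\nabla u|^2$, at this point
$$\partial_t\log P\le pM^{p-1}+C_\Omega\le(p+\tfrac14)M^{p-1},$$
where $C_\Omega=0$ for $\mathbb R^N$. But (7) gives $\partial_t\log(kM^{p+1})\ge(p+1-Ck_0)M^{p-1}$, a contradiction.

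*Step 4: equality in (I) is impossible.* Suppose that $\theta_{ee}=\phi$ for a unit vector $e$. Let $\mathcal P=\partial_t-\Delta+2q\theta^{-1}\nabla\theta\cdot\nabla$. At the contact point, $\mathcal P(\phi-\theta_{ee})\le0$. Differentiating (5) twice gives
$$\mathcal P\theta_{ee}=-\frac{2q}\theta\Big|\nabla\theta_e-\frac{\theta_e\nabla\theta}\theta\Big|^2+q\frac{|\nabla\theta|^2}{\theta^2}\theta_{ee}.$$
Keeping only the $e$ component of the square, we find
$$m\,\mathcal P\theta_{ee}/\phi\le-2qk/r+5qg.$$
By (5) and (7), $m\mathcal Pr\ge r-1-Nkr$. Hence
$$m\,\mathcal P\phi/\phi\ge-k+\tfrac1N(r-1)-kr-g .$$
Using $1/r\ge1-(r-1)$, we obtain
$$0\ge(2q-2)k+\big(\tfrac1N-(2q+1)k\big)(r-1)-(5q+1)g.\tag{9}$$
At the contact point, $ke^{(r-1)/N}\le Cr^{2q}$, so $r\le C\log(1/k)$. By (8),
$$g\le Ck\log^{2q}(1/k)\,(r-1).$$
Since $q>1$, this contradicts (9) when $k_0$ is small.

*Step 5.* Thus (I), (II), (7) and (8) hold on $[t_1,T)$. They give $T<\infty$ and (3). Finally, (4) follows from $1/k\ge1/k_0+\log(m(t_1)/m)$ and $k'=-k^2/m$. ∎

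## 3. Proof of Theorem 2

### Tangent profiles

Suppose the blow-up is of type I, and let $a\in\overline\Omega$. Then $w=w_a$ and $\nabla w$ are bounded for large $s$, and
$$w_s=\mathcal Aw-\beta w+f(w)\quad\text{in }\Omega_s=e^{s/2}(\Omega-a).$$
The energy identity of Giga and Kohn [GK] reads
$$\frac d{ds}\int_{\Omega_s}\Big(\frac{|\nabla w|^2+\beta w^2}2-\frac{|w|^{p+1}}{p+1}\Big)\rho=-\int_{\Omega_s}w_s^2\rho-\frac14\int_{\partial\Omega_s}(y\cdot\nu)|\nabla w|^2\rho .$$
On $\partial\Omega$ we have $|(x-a)\cdot\nu|\le C_a|x-a|^2$, so the last term is $O(e^{-s/2})$. Hence $\int^\infty\!\!\int w_s^2\rho<\infty$.

Every sequence $s_n\to\infty$ therefore has a subsequence along which $w(\cdot,s_n+\cdot)$ and its gradient converge locally uniformly. The limit is a bounded stationary solution $W$, on $\mathbb R^N$ or on a half-space with zero boundary values. We call $W$ a *tangent profile*.

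**Lemma 5.** *If the blow-up is of type I and all tangent profiles at all points are constant, then (ii) holds.*

*Proof.* Since $M\ge\kappa\tau^{-\beta}$, it suffices to show that $\Gamma=\tau^{\beta+1/2}|\nabla u|$ tends to $0$ uniformly as $t\to T$. Suppose instead that $\Gamma(x_n,t_n)\ge\eta$ with $t_n\to T$. We may take $\eta>0$ as small as we like, and assume that $x_n\to a$ or $|x_n|\to\infty$.

For each integer $j\geq 2$ there are $\tau_j<1/j$ and $n$ with $T-t_n<\tau_j/j$ such that
$$\Gamma<\eta\quad\text{for }|x-x_n|\le j\sqrt\tau,\quad \tau_j/j\le\tau\le\tau_j .$$
If $x_n\to a$, this follows from the hypothesis at $a$. If $|x_n|\to\infty$, it follows from the decay of $\nabla u$ at spatial infinity on compact time intervals.

Let $t_j'$ be the first time after $T-\tau_j$ at which $\Gamma=\eta$ at some point $x_j'$ of the region $|x-x_n|\le j\sqrt\tau$. Rescale about $(x_j',T)$ with length $(T-t_j')^{1/2}$ and pass to a limit. Use odd reflection if the limit domain is a half-space. We obtain a solution $U$ on $\mathbb R^N\times(-\infty,0)$ with
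$$|U|\le C|t|^{-\beta},\qquad|\nabla U(0,-1)|=\eta,\qquad|\nabla U|\le\eta|t|^{-\beta-1/2}\ \text{ for }t<-1.$$

Suppose that $p\|U(t_i)\|^{p-1}\ge1/(2|t_i|)$ along some sequence $t_i\to-\infty$. For small $\eta$, Proposition 4 applies from each $t_i$. Since $\|U(t_i)\|\to0$, (3) and (4) give $\nabla U(\cdot,-1)=0$.

Otherwise $f'(U)\le1/(2|t|)$ for all $t\le t_*$, for some $t_*<-1$. The maximum principle then gives
$$\|\nabla U(t_*)\|\le|t/t_*|^{1/2}\|\nabla U(t)\|\to0\quad\text{as }t\to-\infty.$$
Both cases contradict $|\nabla U(0,-1)|=\eta$. ∎

### (i) implies (ii)

Every tangent profile satisfies $|W|\le\kappa$. Thus
$$\int|\nabla W|^2\rho=\int(|W|^{p-1}-\beta)W^2\rho\le0,$$
and Lemma 5 applies.

### (iv) implies (ii)

Let $u_\lambda$ be the solution with data $u_0+\lambda h$. By convexity of $|\cdot|^p$,
$$\big(\partial_t-\Delta-f'(u_\lambda)\big)|u_\lambda|^p\le0$$
in the weak sense. For $|\lambda|\le1$ we have $h\ge c|u_0+\lambda h|^p$. Comparison gives
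$$\partial_\lambda u_\lambda\ge c|u_\lambda|^p .$$
For $t$ near $T$, the function $u_\lambda(x,t)$ is finite for $|\lambda|<\tau/L$. Integrate this inequality in $\lambda$, forward where $u_\lambda>0$ and backward where $u_\lambda<0$. We obtain
$$\|u_\lambda(t)\|\le C\tau^{-\beta}\qquad\text{for }|\lambda|\le\tau/(2L).\tag{10}$$
In particular the blow-up is of type I.

Let $v$ solve $v_t=\Delta v+pu_+^{p-1}v$ with $v(0)=h$ and zero boundary values. As above, $v\ge cu_+^p$. For $\lambda>0$ we have $u_\lambda\ge u$ and
$$f(u_\lambda)-f(u)\ge pu_+^{p-1}(u_\lambda-u).$$
Hence $u_\lambda-u\ge\lambda v$. Taking $\lambda=\tau/(2L)$ in (10) gives $v\le C\tau^{-q}$.

Let $W$ be a tangent profile. In similarity variables, a subsequence of the corresponding time translates of $\tau^qv$ converges to a solution of
$$Z_s=\mathcal LZ:=\mathcal AZ+(pW_+^{p-1}-q)Z,\qquad cW_+^p\le Z\le C,\qquad s\in\mathbb R .$$
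In the half-space case, $Z$ vanishes on the boundary. The equation for $W$ gives, weakly,
$$\mathcal L(W_+^p)\ge p(p-1)W^{p-2}|\nabla W|^2\mathbf 1_{W>0}.$$
Therefore
$$\frac d{ds}\int ZW_+^p\rho\ge c\int W_+^{2p-2}|\nabla W|^2\rho .$$
The integral on the left is bounded, and the right side is independent of $s$. So $\nabla W=0$ on $\{W>0\}$. The same argument applies to $-u$. Thus $W$ is constant, and Lemma 5 applies.

### (ii) implies (i) and (iii)

Condition (ii) holds, with the same $t_0$, for all data in a small ball $\mathcal U$ about $u_0$. The constants below are uniform on $\mathcal U$.

By (7), $(1-Nk)\tau\le m\le\tau$ for $t\ge t_1$. This proves (i). It also shows that $T\le C$ and $M\le C\tau^{-\beta}$ on $[0,T)$. The resulting bound $T\le t+Cm(t)$ makes $T$ upper semicontinuous, hence continuous, on $\mathcal U$.

Put $\mu(s)=\tau^\beta M(t)$. By (3) and (4), there is $s_0$ such that for $s\ge s_0$ and all $a$,
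$$\kappa\le\mu\le\kappa+\frac Cs,\qquad|\nabla w_a|^2\le\frac Cs\,(\mu-|w_a|).\tag{11}$$

Let $S(t,t')$ be the propagator of $\partial_t-\Delta-f'(u)$ on $X$, and write $\tau'=T-t'$. We claim that
$$\|S(t,t')\|\le C(\tau'/\tau)^q,\qquad0\le t'\le t<T.\tag{12}$$
Put $\xi=u/M$ and $\Theta(\xi)=e^{p\xi^2/2}$. For $t\geq t_1$, a direct computation and (3) give
$$\begin{aligned}(\partial_t-\Delta-f'(u))(M^p\Theta)&=pM^{2p-1}(1-\xi^2)\Theta\,\Big(\frac{M'}{M^p}-|\xi|^{p-1}\Big)-M^{p-2}\Theta''|\nabla u|^2\\&\ge M^{2p-1}\big(c(1-|\xi|)^2-Ck(1-|\xi|)\big)\\&\ge-Ck^2M^{2p-1}.\end{aligned}$$
So $M^p\Theta\exp(C\int_{t_1}^tk^2M^{p-1})$ is a supersolution. By (4) it is comparable to $\tau^{-q}$. Since $u$ is uniformly bounded up to $t_1$, this proves (12).

Now take two data $u_0$ and $u_0+h$ in $\mathcal U$ with $t:=T(u_0+h)<T(u_0)$. Follow the segment $u_0+\lambda h$ up to the first $\lambda$ at which the life-span equals $t$. Along it, (12) gives $|\partial_\lambda M(t)|\le CM(t)^p\|h\|$, that is, $|\partial_\lambda m(t)|\le C\|h\|$. At its end, $m(t)\to0$. Hence $T(u_0)-t\le C\|h\|$, which proves (iii).

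Clearly (iii) implies (iv), so the four conditions are equivalent.

### Almost every $\lambda$

If $h$ is admissible for $u_*$, it is admissible for every $u_*+\lambda h$. By comparison, each set $\{\lambda:T(u_*+\lambda h)>t\}$ is an interval. So the life-span is nondecreasing to the left of some $\lambda_*\in[-\infty,\infty]$ and nonincreasing to its right. By Lebesgue's theorem it is differentiable at almost every $\lambda$ where it is finite. At such $\lambda$, (iv) holds. ∎

**Corollary 6.** *Data of ODE type are dense in $\mathcal B$. The same is true within the nonnegative data.*

*Proof.* Let $u_0\in\mathcal B$. The interval $\{\lambda:T(u_0+\lambda|u_0|)>T(u_0)\}$ does not contain $0$. So the life-span is finite on a half-line starting at $0$, and Theorem 2 applies. ∎

## 4. Blow-up points, openness and profiles

In Sections 4–6, $\mathcal U$ is a ball as above and $u_0\in\mathcal U$. We enlarge $s_0$ when necessary. The constants in (13)–(18) are uniform on $\mathcal U$.

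### Locating the blow-up points

We need a barrier estimate. If $\kappa'<\kappa$, then
$$|u|\le\kappa'\tau^{-\beta}\text{ on }B_{2\varrho}(a)\times[T-\varrho^2,T)\ \Longrightarrow\ |u|\le C(\kappa')\varrho^{-2\beta}\text{ on }B_\varrho(a)\times[T-\varrho^2,T).\tag{13}$$
To see this, scale to $\varrho=1$ and fix $\kappa''\in(\kappa',\kappa)$. By (5), the function
$$\kappa''\big(\tau+\eta(4-|x-a|^2)^2\big)^{-\beta}$$
is a supersolution for small $\eta>0$. It dominates $|u|$ on the parabolic boundary.

Let $\bar w_a=\mathbb E|w_a|$. By (11), the variance of $|w_a|$ is at most $C/s$. When $\kappa/2\le\bar w_a\le\kappa$, Kato's inequality gives
$$\bar w_a'\le-\beta\bar w_a+\bar w_a^p+C/s\le-c(\kappa-\bar w_a)+C/s .$$
Also $|w_a(0,s)|\le\bar w_a+Cs^{-1/2}$. Hence there is $C_*$ such that, for $s\ge s_1\ge s_0$,
$$\bar w_a(s_1)<\kappa-C_*/s_1\ \Longrightarrow\ |w_a(0,s)|\le\max\{\bar w_a(s_1),\kappa/2\}+Cs^{-1/2}.\tag{14}$$
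The hypothesis of (14) is open in $a$, so by (13) it excludes blow-up at $a$. Conversely, $\bar w_a\to0$ if $a$ is not a blow-up point. Thus
$$a\text{ is a blow-up point}\iff\bar w_a(s)\ge\kappa-C_*/s\ \text{ for all }s\ge s_0.\tag{15}$$

On $\mathbb R^N$, (14) applies with $s_1=s_0$ for all large $|a|$. Since $\mu\ge\kappa$, the maximum points of $|u|$ stay bounded as $t\to T$. So a blow-up point always exists. By (15) and the continuity of $T$, if $u_0^n\to u_0$, then the blow-up points of $u^n$ stay bounded and accumulate only at blow-up points of $u$.

### Expansion at a blow-up point

Let $a$ be a blow-up point. By (11), $\sqrt{\mu-|w_a|}$ has Lipschitz constant $Cs^{-1/2}$. By (15), $\mathbb E(\mu-|w_a|)\le C/s$. Hence $\mu-|w_a|\le C\langle y\rangle^2/s$. It follows that $a$ lies at a uniformly positive distance from $\partial\Omega$, and that for a fixed sign $\sigma_a$,
$$|\sigma_aw_a-\kappa|\le C\langle y\rangle^2/s.\tag{16}$$

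Write $w=\sigma_aw_a$. Let $\chi\equiv1$ if $\Omega=\mathbb R^N$. Otherwise let $\chi(x)$ be a cutoff of fixed size, supported in $\Omega$ and equal to $1$ near $a$. The errors it creates are bounded and supported in $|y|\ge ce^{s/2}$. So $g:=\frac p\kappa(\chi w-\kappa)$ satisfies
$$g_s=(\mathcal A+1)g+\tfrac12g^2+O(\langle y\rangle^6s^{-3}),\qquad|g|\le C\langle y\rangle^2/s .$$
Integrate the Hermite modes of degree $0$ and $1$ backward from infinity, and those of degree at least $3$ forward from $s_0$. Their total $L^2_\rho$ norm is $O(s^{-2})$. Thus, for a symmetric matrix $A(s)=O(1/s)$,
$$g=-\tfrac14H_A+O(s^{-2})\ \text{ in }L^2_\rho,\qquad H_A=y\cdot Ay-2\operatorname{tr}A.\tag{17}$$
The degree two component of $H_A^2$ is $8H_{A^2}$. Hence $A'=-A^2+O(s^{-3})$, and the bounded matrix $B=sA$ satisfies
$$|sB'-B+B^2|\le C_0/s.\tag{18}$$

Each ordered eigenvalue $b$ of $B$ satisfies (18) almost everywhere. For $s\ge\max(s_0,8C_0)$ this has three consequences.

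* If $sb<-2C_0$, this inequality persists and $sb'\le b/2$. That contradicts boundedness.
* If $sb>4C_0$, then $sb'\ge b/4$ until $b$ reaches $1/2$.
* If $b\ge1/2$, this inequality persists and $b=1+O(s^{-1/2})$.

Hence $B-B^2=O(s^{-1/2})$. By (18), $B'=O(s^{-3/2})$, so
$$A=\Pi/s+O(s^{-3/2})\tag{19}$$
for an orthogonal projection $\Pi$. The point $a$ is nondegenerate exactly when $\Pi=\mathrm{Id}$.

### Openness of $\mathcal G$

Let $u_0\in\mathcal G$ have blow-up point $a$, and let $u_0^n\to u_0$. Fix a large $s_1$ with $B(s_1)\ge\frac34\mathrm{Id}$. The blow-up points of $u^n$ tend to $a$. For large $n$, each of them has sign $\sigma_a$ and satisfies $B\ge\frac12\mathrm{Id}$ at $s_1$, hence at all later times. So they are all nondegenerate.

Suppose that $u^n$ has two of them, $a_1\ne a_2$. Choose $s$ so that $\mathbf e=e^{s/2}(a_2-a_1)$ is a unit vector. Then $w_{a_2}(y,s)=w_{a_1}(y+\mathbf e,s)$. Comparing the linear terms of the two expansions (17) on $B_1$ gives $|A_{a_1}(s)\mathbf e|\le Cs^{-2}$. This contradicts $A_{a_1}\ge\mathrm{Id}/(2s)$, because $s\to\infty$ with $n$. So $\mathcal G$ is open.

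### Proof of (1) and (2)

Let $a$ be nondegenerate, and put
$$W=\Phi(y/\sqrt s)+\frac{N\kappa}{2ps}.$$
We have $\frac z2\cdot\nabla\Phi+\beta\Phi=\Phi^p$ and $\Phi=\kappa-\frac\kappa{4p}|z|^2+O(|z|^4)$. These show that $W$ solves the equation for $w$ up to an error $O(\langle y\rangle^2s^{-2})$. By (11), (17) and (19), the difference $D=|\chi w-W|$ satisfies
$$D_s\le(\mathcal A+1+C/s)D+C\langle y\rangle^2s^{-2},\qquad\|D\|_\rho\le Cs^{-3/2}.$$
Mehler's formula gives $e^{\varsigma\mathcal A}\langle y\rangle^2\le C(1+e^{-\varsigma}|y|^2)$. It also gives $|e^{\varsigma\mathcal A}\varphi(y)|\le C_R\|\varphi\|_\rho$ for $\varsigma\ge1$ and $|y|\le Re^{\varsigma/2}$. Duhamel's formula from time $s-\log s$ then yields $D\le C_Rs^{-1/2}$ for $|y|\le R\sqrt s$. This proves (1).

For $x_0$ near $a$, define a small $\tau_0$ by $|x_0-a|^2=\tau_0|\log\tau_0|$, and set
$$U(x,t)=\sigma_a\tau_0^\beta u(x_0+\sqrt{\tau_0}\,x,T+\tau_0t).$$
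As $x_0\to a$, (1) shows that $U(\cdot,-1)$ converges locally uniformly to a constant smaller than $\kappa$. By (14) and (13), $U$ is uniformly bounded on $B_1\times[-1,0)$. So $U(0,t)$ converges, uniformly up to $t=0$, to the ODE solution
$$\Big((p-1)|t|+\tfrac{(p-1)^2}{4p}\Big)^{-\beta}.$$
Since $\tau_0=(1+o(1))|x_0-a|^2/(2|\log|x_0-a||)$, this proves (2).

## 5. The linearized equation at a blow-up point

The range of $S(t,0)$ is dense in $X$ for every $t<T$. Indeed, a measure annihilating it is the terminal value of an adjoint solution that vanishes at time $0$. Backward uniqueness for the heat equation with bounded potential [LM] shows that this measure is zero.

**Proposition 7.** *To each blow-up point $a$ one can associate nonzero positive functionals $\ell_t=\ell_t^a$ on $X$, for $0\le t<T$, such that $\ell_{t'}=\ell_t\circ S(t,t')$ and the following hold.*

* (a) *$\displaystyle|\ell_t(\varphi)|\le C\tau^{q-N/2}\int|\varphi|\,e^{-c|x-a|^2/\tau}dx$. In particular $\ell_t$ has a density, so it acts on bounded measurable functions.*
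* (b) *If $a\ne a'$ are blow-up points, then $\ell_0^a$ and $\ell_0^{a'}$ are linearly independent.*
* (c) *If $a$ is degenerate, every dense subspace of $X$ contains an $h$ with $\ell_0(h)=0$ such that $v=S(t,0)h$ satisfies*
$$\int^T\tau^{\beta-1}\,\ell_t\big(v^2\,\mathbf 1_{|x-a|\le2\sqrt\tau}\big)\,dt=\infty .$$

*Proof.* Let $v=S(t,t')\varphi$, where $s'=-\log\tau'$ is large. Put $\Lambda=\tau'^q\|\varphi\|$ and $z(y,s)=\tau^q\chi v$. Then
$$z_s=\mathcal Az+Vz+\mathcal E,\qquad V=f'(w)-q.$$
By (11), (16) and (17),
$$V\le C/s,\qquad|V|\le C\langle y\rangle^2/s,\qquad \|V+\tfrac14H_A\|_\rho\le Cs^{-2}.\tag{20}$$
Let $\epsilon(s)=\exp(-ce^s)$ if $\Omega$ is bounded, and $\epsilon=0$ otherwise. By (12) and the gradient estimate for $v$, the cutoff error satisfies
$$\|\mathcal E\|_\rho\le E(s):=C\Lambda\big(1+(s-s')^{-1/2}\big)\epsilon(s).$$

Let $z_0=\mathbb Ez$ and $Y=\|z-z_0\|_\rho$. By (20),
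$$|z_0'|\le Cs^{-2}|z_0|+Cs^{-1}Y+E,\qquad Y'\le-\tfrac14Y+Cs^{-1}|z_0|+E .$$
Young's inequality gives $\|z\|_\rho'\le Cs^{-2}\|z\|_\rho+2E$. Hence $\|z\|_\rho\le CK_0$, where $K_0=\|z(s')\|_\rho+\int_{s'}^\infty E$. The second inequality then gives $\int_{s'}^\infty Y/s\le CK_0/s'$. By the first, $z_0$ has a limit as $s\to\infty$. We call this limit $\ell_{t'}(\varphi)$. It satisfies
$$|\ell_{t'}(\varphi)-\mathbb Ez(s')|\le\frac C{s'}\|z(s')\|_\rho+C\Lambda\epsilon(s').\tag{21}$$
The same limit defines $\ell_{t'}$ for every $t'<T$. Positivity and the composition rule are immediate.

(a) Choose $t'>t$ such that (21) applies and both $t'-t$ and $\tau'$ are comparable to $\tau$. The kernel of $S(t',t)$ is at most a constant times the heat kernel. In the variable $y$, the heat kernel centred at $x$ has $L^2_\rho$ norm at most $C\tau^{-N/2}e^{-c|x-a|^2/\tau}$. Now apply (21) to $S(t',t)\varphi$. For bounded $\Omega$, the last term of (21) obeys the required bound because $|x-a|$ is bounded.

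(b) Fix a cutoff $\chi_1$ with $\mathbf 1_{B_1}\le\chi_1\le\mathbf 1_{B_2}$, and let $\varphi_a=\tau^{-q}\chi_1((x-a)/\sqrt\tau)$. As $t\to T$, (21) gives $\ell_t^a(\varphi_a)\to\mathbb E\chi_1>0$, while (a) gives $\ell_t^{a'}(\varphi_a)\to0$. The same holds with $a$ and $a'$ exchanged. So the functionals are nonzero and independent for $t$ near $T$. The density of the range of $S(t,0)$ transfers this to $t=0$.

(c) Let $\mathbf e\in\ker\Pi$ be a unit vector, and let $P_0=1$ and $P_1=\mathbf e\cdot y$. For large $s'$, choose $h_0,h_1$ in the given subspace with
$$\|\tau'^qS(t',0)h_i-\chi_1(y/s')P_i\|\le1/s'.$$
By (21), $\ell_0(h_0)\to1$ and $\ell_0(h_1)\to0$ as $s'\to\infty$. Put
$$h=h_1-\frac{\ell_0(h_1)}{\ell_0(h_0)}h_0.$$
Then $\ell_0(h)=0$. For the corresponding $z$ we have $\Lambda\le Cs'$ and $\|z(s')-\mathbf e\cdot y\|_\rho\to0$.

Write
$$\zeta:=e^{(s-s')/2}z=\zeta_0+\alpha\cdot y+\zeta_2,$$
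where $\zeta_2$ contains the Hermite modes of degree at least $2$. Let $\tilde E=e^{(s-s')/2}E$, so that $\int_{s'}^\infty\tilde E\to0$ as $s'\to\infty$. Since $\ell_t(v(t))=0$ for every $t$, (21) and (12) give
$$|\zeta_0|\le Cs^{-1}(|\alpha|+\|\zeta_2\|_\rho)+C\tilde E .$$
We have $\mathbb E(y_iy_j)=2\delta_{ij}$ and $\mathbb E(y_iy_jH_A)=8A_{ij}$. Projecting the equation for $\zeta$ and using (19) and (20), we obtain
$$|\alpha'+\Pi\alpha/s|\le Cs^{-3/2}|\alpha|+Cs^{-1}\|\zeta_2\|_\rho+C\tilde E,$$
$$\|\zeta_2\|_\rho'\le-\tfrac14\|\zeta_2\|_\rho+Cs^{-1}|\alpha|+C\tilde E .$$
Since $\Pi\ge0$, the argument used for (21) bounds $|\alpha|+\|\zeta_2\|_\rho$ independently of $s'$. It also gives $\int_{s'}^\infty\|\zeta_2\|_\rho/s\le C/s'$, and $\|\zeta_2\|_\rho\to0$ as $s\to\infty$. Since $\Pi\mathbf e=0$, the total variation of $\alpha\cdot\mathbf e$ on $[s',\infty)$ tends to $0$ as $s'\to\infty$.

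Fix $s'$ large. Then $\frac12\le|\alpha(s)|\le C$, and $\|\zeta-\alpha\cdot y\|_\rho\to0$ as $s\to\infty$. By (21), for $t$ near $T$,
$$\ell_t\big(\tau^{-q}\chi_1(y)\min(1,\zeta^2)\big)\ge c .$$
On $|y|\le2$ we have $v^2=\tau^{1-2q}\zeta^2/\tau'$. So the integrand in (c) is at least $c\tau^{\beta-q}=c/\tau$. ∎

## 6. Density of $\mathcal G$

We want to touch $T$ from below by a paraboloid. If $p<2$ and $u$ changes sign, the Taylor remainder of $f$ need not be quadratic in the perturbation. To control it, we first subtract an auxiliary functional from $T$.

Let $L$ be a Lipschitz constant of $T$ on $\mathcal U$. Fix $1<r<\min(p,2)$, let $G(u)=|u|^r$, and put $d\mathfrak m=e^{-\langle x\rangle}dx\,dt$. Fix an exponent $K$, sufficiently large in terms of $p$ and $\mathcal U$, and define
$$F(u_0)=\int_0^T\!\!\int_\Omega\tau^KG(u)\,d\mathfrak m .$$
By dominated convergence, $F$ is continuous on $\mathcal U$.

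For small $h\in X$, let $\tilde u$ and $\tilde T$ be the solution and the life-span for $u_0+h$. Put
$$d=\tilde u-u,\qquad v=S(t,0)h,\qquad T_h=T-2L\|h\|,$$
$$R=f(\tilde u)-f(u)-f'(u)d,\qquad R_G=G(\tilde u)-G(u)-G'(u)d.$$
Applying (12) along the segment from $u_0$ to $u_0+h$ gives
$$|d|+|v|\le C\|h\|\tau^{-q},\qquad|\tilde u|\le C\tau^{-\beta}\qquad\text{for }t\le T_h.\tag{22}$$
The quantity
$$I(h)=\int_0^{T_h}\!\!\int_\Omega\tau^KR_G\,d\mathfrak m$$
is continuous in $h$, and $0\le I(h)\le C\|h\|^r$. We have the elementary bounds
$$|R|\le Cd^2(|u|+|d|)^{p-2},\qquad R_G\ge cd^2(|u|+|d|)^{r-2}.$$
Since $r<p$, for any $\eta>0$ we have $|R|\le\eta R_G$ where $|u|+|d|$ is small enough. Elsewhere we use (22). This gives
$$\int_0^{T_h}\!\!\int\tau^K|R|\,d\mathfrak m\le\eta I(h)+C_\eta\|h\|^2.\tag{23}$$

**Lemma 8.** *There are a number $F_1\ge0$, bounded uniformly on $\mathcal U$, and a bounded linear functional $F_2$ such that, for small $h$,*
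$$F(u_0+h)-F(u_0)\ge F_1(\tilde T-T)+F_2(h)+\tfrac12I(h)-C\|h\|^2 .$$

*Proof.* Set
$$F_1=K\int_0^T\!\!\int\tau^{K-1}G(u)\,d\mathfrak m,\qquad F_2(h)=\int_0^T\!\!\int\tau^KG'(u)v\,d\mathfrak m.$$
Since $K$ is large, times after $T_h$ contribute $O(\|h\|^2)$ to every term. For $t\le T_h$, expand $(\tilde T-t)^K$ about $\tau$ and use (22). This gives
$$F(u_0+h)-F(u_0)=F_1(\tilde T-T)+F_2(h)+I(h)+\int_0^{T_h}\!\!\int\tau^KG'(u)(d-v)\,d\mathfrak m+O(\|h\|^2).$$
The function $d-v$ solves the linearized equation with source $R$ and zero data. By Kato's inequality, $Y=\int|d-v|e^{-\langle x\rangle}dx$ satisfies
$$Y'\le\frac{C_1}\tau Y+\int|R|e^{-\langle x\rangle}dx .$$
If $K\ge C_1+1$, multiplying by $\tau^K$ and integrating gives
$$\int_0^{T_h}\tau^{K-1}Y\,dt\le\int_0^{T_h}\!\!\int\tau^K|R|\,d\mathfrak m.$$
Since $|G'(u)|\le C/\tau$, (23) with small $\eta$ completes the proof. ∎

**Lemma 9.** *Let $a$ be a blow-up point of $u$, and put $\delta_h=(T-\tilde T)_+$. There is a cylinder $Q=B_\varrho(a)\times[T-\varrho^2,T)$, on which $\sigma_au>0$, such that for all small $h$ and all $\eta>0$,*
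$$\sigma_a\ell_0(h)+\int_0^{T-2\delta_h}\ell_t\big(|R|\mathbf 1_Q\big)\,dt\le C\delta_h+\eta I(h)+C_\eta\|h\|^2.\tag{24}$$

*Proof.* We may assume $\sigma_a=1$. For $t<T-2\delta_h$ we have $\tilde T-t\ge\tau/2$, so $|\tilde u|\le C_2\tau^{-\beta}$. We first find $Q$ such that $\tilde u>0$ on $Q\cap\{t<T-2\delta_h\}$ for all small $h$, including $h=0$.

Rescale so that $a=0$, $T=0$ and $\varrho=1$. Fix $n\ge\max(4,4\beta,8C_2^{p-1})$ and put
$$\Xi=\Big(\frac{(|x|-1)_+}{L_1|t|^{1/4}}\Big)^n,\qquad\underline u=\frac\kappa2\big(\sqrt{|t|}-\Xi\big),\qquad-1\le t<0 .$$
Then $\Xi_t=n\Xi/(4|t|)$ and $\Delta\Xi\le CL_1^{-2}|t|^{-1/2}(1+\Xi)$. For large $L_1$,
$$(\partial_t-\Delta)\underline u\le-\frac\kappa2\,\frac n{8|t|}\,\Xi\le|\tilde u|^{p-1}\underline u .$$
For large $L_2$, we have $\underline u\le-C_2|t|^{-\beta}$ on $|x|=L_2$. The constants $L_1$ and $L_2$ do not depend on the original radius $\varrho$. By (16), if that radius is small and then $h$ is small, the rescaled $\tilde u(\cdot,-1)$ is at least $\kappa/2$ on $B_{L_2}$. Linear comparison gives $\tilde u\ge\underline u>0$ for $|x|\le1$.

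Return to the original variables. Since $f$ is convex on $(0,\infty)$, we have $R\ge0$ on $Q\cap\{t<T-2\delta_h\}$. Duhamel's formula gives
$$\ell_t(d(t))=\ell_0(h)+\int_0^t\ell_{t'}(R(t'))\,dt' .$$
By Proposition 7(a), the left side is at most $C\tau^{q-\beta}=C\tau$.

Outside $Q$, the density of $\ell_t$ is at most $C\tau^Ke^{-\langle x\rangle}$. So (23) controls the contribution of that region for $t\le T_h$. For $T_h<t<T-2\delta_h$, its contribution is $O(\|h\|^2)$, because $|R|\le C\tau^{-q}$. Letting $t\uparrow T-2\delta_h$ proves (24). ∎

We use the density theorem for proximal subgradients ([CLSW, Chapter 1, Theorem 3.1]; see also [BP]):

> Let $\Psi$ be a lower semicontinuous real function on an open subset of a Hilbert space. For a dense set of points $\xi_*$, there are a vector $\zeta$ and a constant $C$ such that $\Psi(\xi_*+\xi)\ge\Psi(\xi_*)+(\zeta,\xi)-C|\xi|^2$ for all small $\xi$.

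**End of the proof of Theorem 1.** By Corollary 6, it suffices to approximate a datum $u_*$ of ODE type. Let $\mathcal U$ be a ball about $u_*$ as above, and let $\mathcal H$ be the space of square-summable sequences. Choose $e_j\in C_c(\Omega)$ with dense span in $X$ and $\|e_j\|\le2^{-j}$. Then $J\xi=\sum_{j\ge1}\xi_je_j$ maps $\mathcal H$ boundedly onto a dense subspace of $X$.

In the nonnegative case, first perturb $u_*$ so that $u_*>0$ in $\Omega$, and require also $|e_j|\le2^{-j}u_*$. Then $u_*+J\xi\ge0$ for $|\xi|<1$.

Fix $\delta_0>0$ with $\delta_0F_1\le\frac12$ on $\mathcal U$. Apply the density theorem to
$$\Psi(\xi)=(T-\delta_0F)(u_*+J\xi).$$
We obtain a touching point $u_0=u_*+J\xi_*$ with $\xi_*$ arbitrarily small. By Lemma 8, there are a bounded linear functional $\mathsf L$ on $\mathcal H$ and a constant $c_1>0$ such that
$$T(u_0+J\xi)\ge T(u_0)-\mathsf L(\xi)+c_1I(J\xi)-C|\xi|^2\tag{25}$$
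for small $\xi$. We claim that $u_0\in\mathcal G$.

*There is only one blow-up point.* Let $a$ be a blow-up point, and suppose $\mathsf L(\xi)\le0$. For $h=\varepsilon J\xi$, (25) gives $\delta_h=O(\varepsilon^2)$. Dividing (24) by $\varepsilon$ and letting $\varepsilon\downarrow0$ gives $\sigma_a\ell_0^a(J\xi)\le0$. Since $\ell_0^a\circ J\ne0$, it follows that $\mathsf L\ne0$ and
$$\sigma_a\,\ell_0^a\circ J=\mu_a\mathsf L\quad\text{for some }\mu_a>0 .$$
As $J$ has dense range, the functionals $\ell_0^a$ of all blow-up points are proportional. By Proposition 7(b), there is exactly one blow-up point $a$.

*It is nondegenerate.* Suppose not. Take $\xi_1$ such that $J\xi_1$ is as in Proposition 7(c). Then $\mathsf L(\xi_1)=0$. Take also $\xi_0$ with $\mathsf L(\xi_0)=1$.

Recall that $I$ is continuous and $0\le I(h)\le C\|h\|^r$. For small $\varepsilon>0$, the intermediate value theorem gives $\lambda\in[0,\varepsilon]$ such that
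$$\lambda=c_1I(h),\qquad h=J(\varepsilon\xi_1+\lambda\xi_0).$$
Then $\lambda=o(\varepsilon)$, and (25) gives $\delta_h\le C\varepsilon^2$. Also $\sigma_a\ell_0(h)=\mu_ac_1I(h)$. Taking $\eta=\mu_ac_1$ in (24), we obtain
$$\int_0^{T-2\delta_h}\ell_t\big(|R|\mathbf 1_Q\big)\,dt\le C\varepsilon^2 .$$
On $Q$ we have $R/\varepsilon^2\to\frac12f''(u)v_1^2$, where $v_1=S(t,0)J\xi_1$. By Fatou's lemma,
$$\int_0^T\ell_t\big(|f''(u)|\,v_1^2\,\mathbf 1_Q\big)\,dt<\infty .$$
By (16), $|f''(u)|\ge c\tau^{\beta-1}$ for $|x-a|\le2\sqrt\tau$ and $t$ near $T$. This contradicts Proposition 7(c).

So $u_0\in\mathcal G$. Together with Section 4, this proves Theorem 1. ∎

## 7. Proof of Theorem 3

For data bounded by $C|x|^{-\gamma}$ we have $e^{t\Delta}|\varphi|\le C'(t+|x|^2)^{-\gamma/2}$. The function $t^{-\gamma(p-1)/2}$ is integrable at $0$. Picard iteration therefore gives solutions on a common interval $(0,t_0]$, with values in $X$, such that
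$$|u^\varphi(t)|\le2e^{t\Delta}|\varphi|,\qquad|u^\varphi(t)-u^{\tilde\varphi}(t)|\le2e^{t\Delta}|\varphi-\tilde\varphi|.\tag{26}$$
These are the solutions considered in [TW]. Put $\varphi_\mu=\mu^\gamma\varphi(\mu\,\cdot)$. Scaling gives
$$\lambda^\vartheta T(\lambda\varphi)=T(\varphi_\mu),\qquad\lambda=\mu^{\gamma-2\beta}.\tag{27}$$
In particular $T(\lambda\psi)=\lambda^{-\vartheta}T(\psi)$. Moreover $T(\psi)<\infty$, by the necessary condition $(p-1)t\|e^{t\Delta}\psi\|^{p-1}\le1$ for existence up to time $t$ [TW, Section 5].

Let $u_1=u^\psi(t_0)\ge0$. For $\lambda$ slightly larger than $1$, the Picard iterates show that $\lambda u_1\le u^{\lambda\psi}(t_0)$. Hence
$$T(\lambda u_1)\ge\lambda^{-\vartheta}T(\psi)-t_0\ge T(u_1)-C(\lambda-1).$$
For $0<\lambda\le1$, comparison gives $T(\lambda u_1)\ge T(u_1)$. So $u_1$ satisfies condition (iv) of Theorem 2 with $h=u_1$. Near $u_1$ in $X$, the life-span is therefore continuous and the blow-up is of ODE type.

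The convergence $\varphi_\mu\to\psi$ in $L^1_{\rm loc}$, the common bound $C|x|^{-\gamma}$ and (26) give $u^{\varphi_\mu}(t_0)\to u_1$ in $X$. Thus $T(\varphi_\mu)\to T(\psi)$, and the blow-up is eventually of ODE type. By (27), this proves the theorem. ∎
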